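\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\rr}{{\mathfrak r}}
\newcommand{\kj}{{\mathcal J}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\oR}{{\overline R}}
\newcommand{\hB}{{\widehat B}}
\newcommand{\Sig}{\Sigma}
\newcommand{\kap}{\kappa}
\DeclareMathOperator{\mt}{mt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\begin{document}
\title{Asymptotically optimal bounds for the analytic order\\ of singular and critical points}
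\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal constant in the problem of realizing a given isolated singularity in the least degree, for all germs whose multiplicity is smaller than the largest possible one by a power of a logarithm. Such a germ in $n$ variables with Milnor number $\mu$ is right equivalent to a polynomial of degree at most $(1+o(1))(n!\,\mu)^{1/n}$, and the constant $n!$ cannot be lowered. The least degree of a T-smooth projective hypersurface with this germ as its only singularity is asymptotic to $(n!\,\tau)^{1/n}$, where $\tau$ is the Tjurina number. For $n=2$ this replaces Shustin's bounds $4\sqrt\mu$ and $3\sqrt\mu$ by $\sqrt{2\mu}$ and $\sqrt{2\tau}$, provided the multiplicity is $o(\sqrt\mu/\log^2\mu)$.
\end{abstract}

\section*{Introduction}

The ground field is $\C$. We fix the number of variables $n\ge2$ and put $q=n(n-1)^2$. Constants in $O(\cdot)$ depend only on $n$.

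{\bf The problem and the main results.}
Let $f:(\C^n,0)\to(\C,0)$ have an isolated critical point, with multiplicity $\mt f$, Milnor number $\mu$ and Tjurina number $\tau$. Following \cite{Sh}, we attach two degrees to $f$. The first, $d(f)$, is the least degree of a polynomial right equivalent to $f$. The second, $e^a(f)$, is the least degree $d$ of a hypersurface in $\PP^n$ whose only singular point is analytically equivalent to $\{f=0\}$ and whose Tjurina scheme $Z^{ea}$ satisfies
\begin{equation}\label{eT}
H^1(\PP^n,\kj_{Z^{ea}}(d-1))=0\ .
\end{equation}
This condition implies that the equianalytic family is T-smooth, that is, smooth of the expected dimension.

For $n=2$, Shustin \cite{Sh} proved that $d(f)<4\sqrt\mu-1$, that $e^a(f)\le3\sqrt\mu-1$ for non-simple germs, and that any analytic types with $\sum\mu_i\le(d^2-2d+3)/9$ occur on an irreducible curve of degree $d$. For $n\ge3$ he conjectured that $d(f)\le a_n\mu^{1/n}$ and proved this for type $A_k$. We know of no better published bounds for arbitrary analytic types of plane curve singularities; see \cite{GLS,GS}. Optimal coefficients have been obtained by patchworking for many singular points of fixed special types, for instance simple \cite{SW} or ordinary \cite{GS} ones. There each point imposes a bounded number of conditions. In the problem of the analytic order, a single point has to use up almost all coefficients of the polynomial.

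One always has $\mt f\le\mu^{1/n}+1$. We show that
$$d(f)\le(1+o(1))\,(n!\,\mu)^{1/n}\qquad\text{if}\quad \mt f=o\bigl(\mu^{1/n}/\log^q\mu\bigr)$$
(Theorem \ref{t3}, section \ref{s4}). The constant is the best possible in every dimension (Theorem \ref{t4}, section \ref{s4}). For the second degree we obtain an asymptotic formula,
$$e^a(f)=(1+o(1))\,(n!\,\tau)^{1/n}\qquad\text{if}\quad \mt f=o\bigl(\tau^{1/n}/\log^q\tau\bigr)$$
(Theorem \ref{t2}, section \ref{s3}). These statements hold for all analytic types, not only general ones. More generally, $s$ singularities of multiplicities $o(d/\log^qd)$ occur on a T-smooth irreducible hypersurface of degree $d$ as soon as
$$\sum\tau_i+O(s)\le(1-\eps)\,\frac{d^n}{n!}$$
with a fixed $\eps>0$ (Theorem \ref{t1}, section \ref{s3}). For curves in this range the coefficient $1/9$ thus becomes $1/2$, which is the largest one compatible with T-smoothness. For plane germs of any multiplicity we prove the weaker bounds $\sqrt{8\mu}+O(1)$ and $\sqrt{8\tau}+O(1)$ (Theorem \ref{t5}, section \ref{s5}).

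{\bf Outline of the proof.}
The method of \cite{Sh} replaces the equivalence class of $f$ by an affine subspace contained in it. This multiplies the number of conditions by a constant. We keep the whole class and use the fact that its tangent spaces are ideals.

For varieties with this property, existence of a transversal intersection with a linear system can be deduced from any degeneration, however singular (Lemma \ref{llift}). Indeed, by Thom's condition the limit tangent spaces contain the tangent space to a family of solutions, and hence the whole ideal which it generates. This gives a nonlinear version of the Horace method of Hirschowitz \cite{H,AH}.

We first degenerate the class of $f$ to about $\log^n\mu$ independent smaller pieces (Lemma \ref{lsplit}). The bound on the multiplicity makes this step cheap. The Horace method then turns each piece, without changing its codimension, into a pattern of vanishing conditions on polynomials in one variable (Lemma \ref{lhor}). We know very little about these patterns, but we are free to shift them, and random shifts distribute the conditions almost evenly. Affine subspaces in the spirit of \cite{Sh} are used only to bound the size of the patterns and the error terms.

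\begin{remark}
One would like to have $d(f)\le(1+o(1))(n!\,\mu)^{1/n}$ with no hypothesis on the multiplicity. We neither prove nor disprove this, even for ordinary multiple points in the plane. In Theorem \ref{t1} some hypothesis is necessary. Two general ordinary $m$-fold points have $\tau_1+\tau_2=\frac32m^2+O(m)$ \cite{BGM}, while by B\'ezout's theorem they do not lie on an irreducible curve of degree less than $2m$.
\end{remark}

\section{Natural varieties associated with singular and critical points}

\subsection{Natural varieties and their limits}
Let $A$ be a commutative $\C$-algebra and $M$ an $A$-module, for the moment of finite dimension. Varieties are irreducible.

\begin{definition}
A Zariski closed set $\Sig\subset M$ is {\it natural} if the tangent space at a general point of each of its components is a submodule.
\end{definition}

The word is borrowed from the theory of Frobenius manifolds \cite{St}.

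A {\it degeneration} is an algebraic family of linear isomorphisms $g_t:M\to M_0$, where $t\ne0$ runs over a smooth pointed curve, together with finitely many families $a(t)\in A$ such that the operators $g_ta(t)g_t^{-1}$ are regular at $t=0$. The values of these operators at $t=0$ generate an algebra $A_0$ acting on $M_0$.

For a natural variety $\Sig$, the {\it limit} $\Sig_0=\lim g_t\Sig$ is the fibre over $0$ of the closure of the family. It is empty or of pure dimension $\dim\Sig$, and the limit of a product is the product of the limits. A {\it limit tangent space} at $P\in\Sig_0$ is a limit of spaces $g_tT_Q\Sig$, where $Q$ is a smooth point, $t\to0$ and $g_tQ\to P$. It is an $A_0$-submodule. We use the generic validity of Thom's condition for maps to a curve \cite{Hi,HMS}:
\begin{itemize}
\item[(T)] if $X\subset\Sig_0$ is a variety and $P\in X$ is general, then every limit tangent space at $P$ contains $T_PX$.
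\end{itemize}
For the trivial degeneration $g_t=\mathrm{id}$ this is Whitney's condition (a).

The basic example comes from a submodule $M'\subset M$. Let $g_t$ act as $1$ on $M'$ and as $t^{-1}$ on a linear complement. Then $M_0$ is the $A$-module $\gr M=M/M'\oplus M'$. We denote the limit of $\Sig$ by $\gr\Sig$. The limit of a linear subspace $V$ is $\gr V=(V+M')/M'\oplus(V\cap M')$.

\begin{lemma}\label{lnat}
(1) The limit of a natural variety is natural over $A_0$.

(2) Translates, products and arbitrary intersections of natural sets are natural. So are the closures of their images under homomorphisms.

(3) Let $M=\bigoplus M_\alpha$, and let a natural variety $\Sig$ be invariant under the scaling of each summand. If $(P_\alpha)\in\Sig$, then $\bigoplus AP_\alpha\subset\Sig$. In particular, natural cones are invariant under the units of $A$.

(4) Let $M=A$, let $P$ be a general point of a natural variety $\Sig$, and put $T=T_P\Sig$. The kernel $T'\subset T$ of the differential of the Gauss map $P\mapsto T_P\Sig$ is an ideal containing $T^2$, and $P+T'\subset\Sig$. If $\Sig$ is a cone, then $AP+T^2\subset\Sig$.
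\end{lemma}

\begin{proof}
(1) Apply (T) to a component of $\Sig_0$ and compare dimensions.

(2) Translates and products are clear, and images are handled by generic smoothness. For a submodule $M'$, the set $\Sig\cap M'$ is the projection of $\gr\Sig$ to $M'$, so it is natural. The intersection of two sets is the intersection of their product with the diagonal. Any intersection reduces to a finite one.

(3) The linear vector fields $P\mapsto aP_\alpha$ are tangent to $\Sig$, so their flows preserve $\Sig$. Exponentials are dense in a finite-dimensional commutative algebra.

(4) The second fundamental form $T\times T\to A/T$ sends $(u,v)$ to the derivative along $u$ of a tangent field extending $v$. Tangent fields can be multiplied by elements of $A$, so the form is $A$-linear in $v$. It is also symmetric. Hence its kernel $T'$ is an ideal, and $T'\supset T^2$ because $T$ annihilates $A/T$. General fibres of a Gauss map are open subsets of affine spaces \cite{GH}, so $P+T'\subset\Sig$. For a cone, multiply this inclusion by units and take the closure.
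\end{proof}

\subsection{Regular linear systems}

\begin{definition}
A linear subspace $V\subset M$ is {\it regular} for a set $\Sig\subset M$ (over $A$) if there is a variety $X\subset V\cap\Sig$ such that $V+A\cdot T_PX=M$ for general $P\in X$.
\end{definition}

This property persists when $V$ or $\Sig$ is enlarged, and under direct sums.

\begin{lemma}\label{llift}
Consider a degeneration of a natural variety $\Sig$, an algebraic family of subspaces $V_t\subset M$, $t\neq0$, and a subspace $V_0\subset\lim g_tV_t$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $V_0$ is regular for $\Sig_0$ over $A_0$;
\item[(b)] there are a point $P\in V_0\cap\Sig_0$ and a subspace $N$, contained in all limit tangent spaces at $P$, such that $V_0+A_0\cdot(V_0\cap N)=M_0$.
\end{itemize}
Then $V_t$ is regular for $\Sig$ for general $t$.
\end{lemma}

\begin{proof}
By (T), (a) implies (b) with $N=T_PX$. Assume (b). Transport everything to $M_0$ by $g_t$, writing $\Sig_t$ and $V_t$ for the images, and let $A_t$ be the algebra generated by the given operators. We may assume that $V_0=\lim V_t$. Put $e=\dim V_0-\codim\Sig$.

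Let $\mathcal S$ be the total space of the family $\Sig_t$, including $t=0$. Let $\mathcal T$ be the closure of the set of triples $(Q,t,T_Q\Sig_t)$ with $t\ne0$ and $Q$ smooth. It is proper over $\mathcal S$. The conditions
\begin{equation}\label{eopen}
V_t+T=M_0,\qquad V_t+A_t\cdot(V_t\cap T)=M_0
\end{equation}
define an open subset of $\mathcal T$, which by (b) contains the fibre over $(P,0)$. So they hold over a Zariski neighbourhood $\Omega$ of $(P,0)$.

For any $t$, let $X\subset V_t\cap\Sig_t$ be a variety meeting $\Omega$. By (T), applied at this value of $t$, a general $Q\in X$ satisfies $T_QX\subset V_t\cap T$ for some $(Q,t,T)\in\mathcal T$. Hence $\dim X\le e$. On the other hand, a component through $(P,0)$ of the intersection of $\mathcal S$ with the family $V_t$ has dimension at least $e+1$. So it dominates the curve, and for general $t$ there is an $X$ as above with $\dim X=e$. Then $T_QX=V_t\cap T$, and (\ref{eopen}) gives the claim.
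\end{proof}

From now on $A$ is a complete Noetherian semilocal algebra with radical $\rr$ and residue fields $\C$, and $M$ is finitely generated. Natural sets are preimages of natural sets in quotients of finite length, and limits are computed in such quotients. The spaces $V$ remain finite-dimensional. Regularity passes to quotients. Conversely, it can be checked modulo $\rr^KM$ for any large $K>\dim V$: if $V+N+\rr^KM=M$ for a submodule $N$, then $\rr^{K-1}M\subset N+\rr^KM$, so $\rr^KM\subset N$ by Nakayama's lemma. Thus Lemmas \ref{lnat} and \ref{llift} continue to apply.

\begin{lemma}\label{lext}
Let $V$ be regular for a natural variety $\Sig\subset M$.

(1) Let $A'\subset A$ be a subalgebra, and $H\ni1$ a finite-dimensional subspace with $A'H=A$. Then $HV$ is regular for $\Sig$ over $A'$.

(2) Let $L$ be a submodule of finite colength in a module $M'$. Suppose that a subspace $\widetilde V\subset M'\oplus M$ maps onto $M'/\rr L$, and that the projection to $M$ of the kernel of this map contains $V$. Then $\widetilde V$ is regular for $L\times\Sig$.
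\end{lemma}

\begin{proof}
Take $X$ and a general $P\in X$ as in the definition. By (T), all limit tangent spaces of $\Sig$ at $P$ contain $N=A\cdot T_PX$. We check condition (b) of Lemma \ref{llift} for the trivial degeneration.

In (1), the space $HV\cap N$ contains $H\cdot T_PX$, which generates $N$ over $A'$.

In (2), lift $P$ to $\widetilde V\cap(\rr L\oplus M)$ and put $\widetilde N=L\oplus N$. Then $\widetilde V+\widetilde N=M'\oplus M$. The space $\widetilde V\cap\widetilde N$ contains $0\oplus T_PX$ modulo $\rr L$, and it maps onto $L/\rr L$ because $V+N=M$. By Nakayama's lemma it generates $\widetilde N$.
\end{proof}

\subsection{Natural varieties associated with analytic types}\label{sorb}
Let $R$ be the ring of formal power series in $n$ variables, $\mm$ its maximal ideal and $J(f)$ the Jacobian ideal of $f$. For an isolated critical point put
$$\Sig^R(f)=\{f\circ\varphi\},\qquad \Sig^K(f)=\{u\cdot(f\circ\varphi)\ :\ u\in1+\mm\}\ ,$$
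where $\varphi$ runs over the automorphisms tangent to the identity. These orbits are finitely determined \cite{BPW}. As orbits of unipotent groups they are closed and smooth. Their tangent spaces at $P$ are $\mm^2J(P)$ and $\mm P+\mm^2J(P)$, which are ideals of order $\mt f+1$. Thus both are natural varieties, and
\begin{equation}\label{ecod}
\codim\Sig^R(f)\le\mu+n^2+n,\qquad\codim\Sig^K(f)\le\tau+n^2+n+1\ .
\end{equation}

\begin{definition}
The {\it analytic order} $\ord(S_1,\dots,S_s)$ of natural varieties $S_p\subsetneq R$ is the least $d$ with the following property. For some $s$ distinct points of $\C^n$ and some identifications of their completed local rings with $R$, the polynomials of degree $\le d$ form a subspace of $R^s$ which is regular for $\prod S_p$ over $R^s$.
\end{definition}

In particular, $d(f)\le\ord(\Sig^R(f))$.

\subsection{Ideals contained in natural varieties}
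Write $R=\C[[z,y]]$ with $y=(y_1,\dots,y_{n-1})$, and let $\nn$ be the maximal ideal of $\oR=\C[[y]]=R/(z)$. Let $T\subset R$ be an ideal of order $m\ge1$ and colength $c$. Then, for a general linear form $z$,
\begin{equation}\label{elech}
\dim R/T^2\le(n+1)!\,c,\qquad \dim R/(T^2+(z))=O\bigl(m^{\frac1{n-1}}c^{\frac{n-2}{n-1}}\bigr)\ .
\end{equation}
Indeed, let $e_j$ be the multiplicity of the restriction of $T$ to a general $j$-plane. Comparison with minimal reductions bounds the two colengths by $(n+1)e_n$ and $ne_{n-1}$. Now $e_1=m$, and $e_n\le n!\,c$ by Lech's inequality \cite{Le}. Finally, $e_{n-1}^{n-1}\le e_1e_n^{n-2}$, since the sequence $e_j$ is log-convex \cite{Te,RS}.

We shall use Borel's fixed point theorem much as in the theory of generic initial ideals, but for groups of nonlinear coordinate changes.

\begin{lemma}\label{lbor}
Let $I\subset\C[[x_1,\dots,x_e]]$ be an ideal of colength $\ell$, invariant under all automorphisms with diagonal linear part. Then $I$ contains all monomials of degree at least $2(e!\,\ell)^{1/e}$.
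\end{lemma}

\begin{proof}
The ideal is monomial, and its order $m$ satisfies $m^e/e!\le\ell$. It is stable under the derivations $x_ix_j\partial/\partial x_l$. So in a monomial of degree $m$ in $I$ we may replace each of the $m$ factors by an arbitrary quadratic monomial.
\end{proof}

Let $B$ be the group of automorphisms of $\oR$ with diagonal linear part, acting on $R$ with $z$ fixed. Let $\hB$ be generated by $B$, the scalings of $z$ and the multiplications by nonzero constants. On jets it acts as a connected solvable group. Let $G$ be the group of automorphisms $(z,y)\mapsto(z,y+z\phi(z,y))$. It is normalized by $\hB$.

\begin{definition}
A natural variety $\Sig\subset R$ has {\it type} $(\kap,\ell)$ if it is $\hB$-invariant and contains a $\hB$-invariant ideal $I\supset\nn^\kap R$ of colength at most $\ell$. It is {\it tight} if, in addition, $\Sig\subset\nn^\kap+(z)$.
\end{definition}

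Such a variety is a cone, and $I$ is monomial.

\begin{lemma}\label{lnorm}
(1) For $i=1,\dots,s$, let a natural variety $\Sig_i\subset R$ contain a translate of an ideal $J_i$ of colength $\ell_i$, and let
$$\kap\ge2\bigl((n-1)!\,\dim R/(J_i+(z))\bigr)^{1/(n-1)}\ .$$
Then $\prod\Sig_i$ can be turned into a product of varieties of types $(\kap,\ell_i)$ by successively taking limits under the diagonal action of $\hB$ and passing to components.

(2) A variety of type $(\kap,\ell)$ contains, in codimension at most $\kap^{n-1}$, a tight variety of type $(\kap,\ell+\kap^{n-1})$.
\end{lemma}

\begin{proof}
(1) After each limit we keep a component which contains the limit of the ideal. The limit of $t\Sig_i$ is a cone containing $J_i$. Next, the limit of $J_i$ under $z\mapsto tz$ contains ${\mathfrak a}_iR$, where ${\mathfrak a}_i$ is the image of $J_i$ in $\oR$. Now regard the cones, the ideals in them and the ideals ${\mathfrak a}_i$ as one point of a product of Hilbert schemes and Grassmannians. The closure of its $\hB$-orbit contains a fixed point, which can be reached along a curve in $\hB$. The limit of ${\mathfrak a}_i$ contains $\nn^\kap$ by Lemma \ref{lbor}.

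(2) Intersect $\Sig$ and $I$ with $\nn^\kap+(z)$, and use Lemma \ref{lnat}(2).
\end{proof}

\begin{lemma}\label{lround}
Let $\Sig$ have type $(\kap,\ell)$.

(1) If $k\ge2(n!\,(\ell+\kap^n))^{1/n}$, then $\lim\gamma_t\Sig\supset\mm^k$ for some family $\gamma_t\in G$.

(2) Let $\Sig$ be tight. Form $\gr R=\oR\oplus R$ using the submodule $zR\cong R$. Then $\gr(\gamma\Sig)\supset\nn^{2\kap}\times\gamma\Sig$ for all $\gamma\in G$.
\end{lemma}

\begin{proof}
(1) The ideal $I'=z^\kap I+\nn^\kap R$ has colength at most $\ell+\kap^n$. By Borel's theorem and Lemma \ref{lbor}, it degenerates under automorphisms with diagonal linear part to an ideal containing $\mm^k$. By semicontinuity there are coordinates $(\xi_0,\dots,\xi_{n-1})\equiv(z,y)\bmod\mm^2$ such that the polynomials of degree $<k$ in $\xi$ span $R/I'$.

Let $\psi$ be the automorphism which fixes $y$ and sends $\xi_0$ to $z$. Then $\psi(I')\subset I$, because
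$$\psi(z^{\kap+a}y^\alpha)\in y^\alpha\mm^{\kap+a}\subset z^ay^\alpha R+\nn^\kap R\ .$$
So the polynomials of degree $<k$ in $z,\psi\xi_1,\dots,\psi\xi_{n-1}$ span $R/I$. Applying an element of $B$, which preserves $I$, we make the last $n-1$ functions congruent to $y$ modulo $z$. Thus $\C[z,y]_{<k}+\gamma I=R$ for some $\gamma\in G$.

Let $h_t$ be the substitution $(z,y)\mapsto(z,y)/t$, and put $\gamma_t=h_t\gamma h_t^{-1}$, so that $\gamma_tI=h_t\gamma I$. Every form of degree $\ge k$ is the highest degree part of a polynomial in $\gamma I$. Hence it lies in $\lim\gamma_tI$.

(2) The group $G$ acts trivially on $R/(z)$, so we may take $\gamma=1$. The variety $\Sig$ projects onto $\nn^\kap\subset\oR$, and so does $T=T_P\Sig$ for general $P$. Then $T^2$ projects onto $\nn^{2\kap}$. For $F\in T^2$ we have $zP+tF\in\Sig$ by Lemma \ref{lnat}(4), whence $(F|_{z=0},P)\in\gr\Sig$.
\end{proof}

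\section{Analytic order of natural varieties}

\subsection{The principal bound}

\begin{proposition}\label{pmain}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Let $D\ge2$ and $1\le m\le\delta D/\log^qD$. Let $S_1,\dots,S_s\subsetneq R$ be natural varieties whose general tangent spaces are ideals of order at most $m$, and suppose that $\sum\codim S_p\le D^n/n!$. Then
$$\ord(S_1,\dots,S_s)\le(1+\eps)D\ .$$
\end{proposition}

The proof is given in section \ref{sproof}, after two lemmas.

\subsection{Splitting into independent pieces}\label{ssplit}
Let $S_1,\dots,S_s$ have types $(\kap,\ell_p)$, and put $\ell=\sum\ell_p$, $c=\sum\codim S_p$. Translate $S_p$ to the point $(z,y)=(p+1,0)$. Fix $r\ge2$, let $\omega_1,\dots,\omega_r$ be the $r$-th roots of unity, and put $u_i=1/(z-\omega_i)$. Introduce the ring
$$A_0=\oR[[z_1,\dots,z_r]]/(z_iz_j:i\ne j)=\{(Q_1,\dots,Q_r)\in R^r\ :\ Q_1\equiv\dots\equiv Q_r\bmod z\}\ .$$

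Choose large integers $K$ and $K_p$ with $\sum K_p=rK+1$, and consider $\prod S_p$ in
$$M=\bigoplus_p\C[z,y]/\bigl((z-p-1)^{K_p},\ (y)^K\bigr)\ .$$
The functions $1$ and $u_i^b$, $1\le b\le a$, span a complete linear system $E_a$ of degree $ra$ on $\PP^1$. Hence $M=E_K\otimes\oR/\nn^K$ as a vector space, and we can define isomorphisms
\begin{equation}\label{edeg}
g_t:M\to A_0/(z_1^{K+1},\dots,z_r^{K+1},\nn^K),\qquad (tu_i)^ay^\alpha\mapsto z_i^ay^\alpha,\quad 0\le a\le K\ .
\end{equation}
We have $u_iu_j^a\in E_a$ for $i\ne j$, $a\ge1$, and $u_i^{K+1}$ is equal in $M$ to an element of $E_K$. So multiplication by $tu_i$ tends to multiplication by $z_i$. Thus (\ref{edeg}), with the operators $tu_i$ and $y_j$, is a degeneration to an $A_0$-module. Below, $\gr A_0=\oR\oplus R^r$ is formed with the ideal $\bigoplus z_iR\cong R^r$.

\begin{lemma}\label{lsplit}
The set $\lim g_t\prod S_p$ contains a natural variety $\Sig$ such that
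$$\gr\Sig\supset\nn^{2\kap}\times\Sig_1\times\dots\times\Sig_r\ ,$$
where the $\Sig_i\subset R$ are tight of type $(\kap',\ell')$, and
$$\kap'=4n\kap,\qquad\ell'=O(\ell/r+\kap^{n-1}),\qquad\sum\codim\Sig_i\le c+O(r\kap^{n-1})\ .$$
\end{lemma}

\begin{proof}
{\bf Step 1.} The monomial ideals in the $S_p$ are given by the vanishing of the coefficient of each $y^\alpha$, $|\alpha|<\kap$, on a divisor of the $z$-axis. The degrees $l_\alpha$ of these divisors have sum at most $\ell$. If $r(a-1)\ge l_\alpha$, then $u_i^a$ can be corrected by an element of $E_{a-1}$ so as to vanish on the divisor. So the limit contains the linear space spanned by $\nn^\kap A_0$ and the monomials $z_i^ay^\alpha$ with $r(a-1)\ge l_\alpha$.

Intersect the limit with the ideal $\nn^\kap+(z_1,\dots,z_r)$, and let $\Sig$ be a component containing that linear space. It is a natural cone, invariant under the diagonal action of $\hB$. It projects onto $\nn^\kap\subset\oR$. With $N=\dim\oR/\nn^\kap\le\kap^{n-1}$ we have $\codim\Sig\le c+N$.

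Let $\Pi_i\subset R$ be the closure of the $i$-th projection of $\Sig$, and let $c_i$ be its codimension. The linear space above shows that $c_i\le\ell/r+2N$. Take a general point $P=(P_i)\in\Sig$. The ideals $T_i=T_{P_i}\Pi_i$ are the projections of $T_P\Sig$, and each of them maps onto $\nn^\kap$. The space $A_0\cap\bigoplus T_i$ contains $T_P\Sig$ and has codimension $N+\sum(c_i-N)$ in $A_0$. Hence
\begin{equation}\label{eci}
\sum c_i\le c+rN\ .
\end{equation}

{\bf Step 2.} Let $\chi$ be a holomorphic vector field on $\Pi_i$ near $P_i$. At a point $Q\in\Sig$ near $P$, lift $\chi(Q_i)$ to $T_Q\Sig$ and multiply it by $z_i$. This shows that the field $(0,\dots,z\chi(Q_i),\dots,0)$ is tangent to $\Sig$. Its flow changes only $Q_i$, and does so independently of the other coordinates. Composing such flows, we obtain smooth germs $Y_i\ni P_i$ with tangent spaces $zT_i$ and with $\prod Y_i\subset\Sig$.

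Let $Q\in\prod Y_i$, $F_i\in(T_{Q_i}\Pi_i)^2$ and $F\in(T_Q\Sig)^2$. Then $z_iF_i\in(T_Q\Sig)^2$, and Lemma \ref{lnat}(4) gives
$$(z_1+\dots+z_r)Q+\sum z_iF_i+tF\in\Sig\ .$$
Here $F|_{z=0}$ is an arbitrary element of $\nn^{2\kap}$. Thus, if $Y_i^+$ is the Zariski closure of the set of all $Q_i+F_i$, then $\prod Y_i^+$ lies in
$$\Xi=\{Q\in R^r\ :\ \nn^{2\kap}\times\{Q\}\subset\gr\Sig\}\ .$$
The variety $Y_i^+$ contains $P_i+T_i^2$. The differential of its parametrization at $(P_i,0)$ has image $zT_i+T_i^2$, so
\begin{equation}\label{eY}
\codim Y_i^+\le\dim R/(zT_i+T_i^2)\le c_i+(2\kap)^{n-1}\ .
\end{equation}

{\bf Step 3.} The set $\Xi$ is $\hB$-invariant, and natural over $A_0$ by Lemma \ref{lnat}. Enlarge $\prod Y_i^+$ to a maximal product of varieties $\prod\Sig_i\subset\Xi$. By maximality, $\Sig_i$ is a component of an intersection of slices of $\Xi$ parallel to the $i$-th summand. Since $A_0$ maps onto the $i$-th copy of $R$, Lemma \ref{lnat}(2) shows that $\Sig_i$ is natural over $R$.

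Apply Lemma \ref{lnorm}(1) with $J_i=T_i^2$, and then Lemma \ref{lnorm}(2). The product stays inside $\Xi$. The image of $J_i$ in $\oR$ is $\nn^{2\kap}$, so $\kap'=4n\kap$ is admissible. The remaining estimates follow from (\ref{elech}), (\ref{eci}) and (\ref{eY}).
\end{proof}

\subsection{The Horace method for natural varieties}
Consider the following elements of $R^r$:
\begin{equation}\label{exv}
x=\bigl(\omega_i(1+y_1)\bigr)_i,\qquad v_1=\bigl(\tfrac{\omega_i}{r}(1+y_1)^{-r}z\bigr)_i,\qquad v_j=(y_j+\theta_{ij})_i,\quad 2\le j\le n-1\ .
\end{equation}
The numbers $\theta_{ij}$ are still to be chosen, and we put $\theta_{i1}=0$. So the $r$ copies of $R$ are the completed local rings at $r$ points of the hyperplane $v_1=0$ in the space with coordinates $x,v$.

\begin{lemma}\label{lhor}
Let $\Sig_1,\dots,\Sig_r$ be tight of type $(\kap,\ell)$. Let $k$ be as in Lemma \ref{lround}(1), and put $\Lambda=\{0,\dots,k\}^{n-1}$. There are functions $\nu_i:\Lambda\to\{0,\dots,k\}$ with $\sum_\alpha\nu_i(\alpha)=\codim\Sig_i$ for which the following holds.

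Take any $\sigma^1,\dots,\sigma^r\in\Z_{\ge0}^{n-1}$ and put
$$\lambda(\beta)=\sum_{i\,:\,\beta\in\sigma^i+\Lambda}\bigl(\nu_i(\beta-\sigma^i)+1\bigr)\ .$$
Then the $\theta_{ij}$ can be chosen so that, for every finite-dimensional $U\subset\oR^{\,r}$ mapping onto $(\oR/\nn^{2\kap+1})^r$, the space
\begin{equation}\label{eW}
\sum_{b<\max_i\sigma_1^i}v_1^bU\ +\sum_{\beta\,:\,\lambda(\beta)>0}v^\beta\,\C[x]_{<\lambda(\beta)+r(2\kap+1)}
\end{equation}
is regular over $R^r$ for $\prod\gamma_i\Sig_i$, with some $\gamma_i\in G$.
\end{lemma}

It is essential that the functions $\nu_i$ do not depend on the shifts $\sigma^i$.

\begin{proof}
{\bf Step 1. Definition of $\nu_i$.} On the $i$-th copy of $R$ use the coordinates $\xi=x-\omega_i$ and $\zeta_j=v_j-\theta_{ij}$, which do not depend on $\theta$. For $a\in\Lambda$ let $R[a]$ be the space $R$ with a modified module structure: $\zeta_j$ acts as usual on the monomials divisible by $\zeta_j^{a_j}$, and by zero on the other monomials. Passing to $\gr$ with respect to the submodule $\zeta_j^{a_j+1}R$ increases $a_j$ by one.

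Subject $\Sig_i$ to the following degenerations, keeping after each of them a component which contains $\mm^k$.
\begin{itemize}
\item[(i)] The degeneration of Lemma \ref{lround}(1).
\item[(ii)] For $j=1,\dots,n-1$ in turn: raise $a_j$ from $0$ to $k$ by passing to $\gr$ $k$ times, and then apply the {\it contraction}, which multiplies $\xi^e\zeta^\alpha$ by $t^{\max(\alpha_j-k,0)}$.
\item[(iii)] The module is now $\bigoplus_{\alpha\in\Lambda}R_\alpha$, where $R_\alpha=\zeta^\alpha\,\C[[\xi,\ \zeta_j:\alpha_j=k]]$. For each $\alpha$ in lexicographic order, multiply $R_\alpha$ by $t$.
\end{itemize}
A contraction conjugates $\zeta_j$ to $t\zeta_j$, so it does not change the module structure. The degenerations (ii) and (iii) rescale monomials, so they preserve $\mm^k$.

The resulting natural variety $L_i$ is invariant under the scaling of each $R_\alpha$. It contains the sum of those $R_\alpha$ for which some $\alpha_j=k$, and the other summands are copies of $\C[[\xi]]$. Lemma \ref{lnat}(3), applied to a general point, gives
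$$L_i=\bigoplus_\alpha\xi^{\nu_i(\alpha)}R_\alpha\ ,$$
where $\nu_i(\alpha)\le k$, and $\nu_i(\alpha)=0$ if some $\alpha_j=k$. The codimension has not changed.

{\bf Step 2. The last stage.} Put
$$\pi_b=\prod_{i\,:\,\sigma_1^i>b}(x-\omega_i)^{2\kap+1},\qquad V_\beta=\pi_{\beta_1}\C[x]_{<\lambda(\beta)},\qquad V=\bigoplus_\beta V_\beta\ .$$
Map $F\in V_\beta$ to $F\zeta^{\beta-\sigma^i}$ in the $i$-th module if $\beta\in\sigma^i+\Lambda$, and to zero otherwise. In the first case $\pi_{\beta_1}(\omega_i)\ne0$. By Hermite interpolation, $V_\beta$ maps onto the sum of the spaces $\C[\xi]/(\xi^{\nu_i(\beta-\sigma^i)+1})$ over these $i$. So the image of $V$ is transversal to $\bigoplus L_i$, and their intersection generates $\bigoplus L_i$. This means that the image is regular for $\prod L_i$.

For each $\beta$ in lexicographic order, multiply the summands $R_{\beta-\sigma^i}$ of all the modules by $t$ simultaneously. This preserves the image of $V$ and performs (iii) on each factor. By Lemma \ref{llift}, the image of $V$ is regular for the product of the varieties obtained at the end of (ii).

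{\bf Step 3. Going back.} We define intermediate states $(j,b)$, where $1\le j\le n-1$ and $b\ge0$. In the state $(j,b)$, an element $F\in V_\beta$ is mapped to $F\prod_lm_{il}(\beta_l)$ in the $i$-th module. Writing $\sigma=\sigma_l^i$, the factors are
$$m_{il}(e)=\begin{cases}
(\zeta_l+\theta_{il})^e&\text{if } l>j,\\
(\zeta_l+\theta_{il})^{e-b}\ \text{ for } e\ge b&\text{if } l=j,\ b\le\sigma,\\
\zeta_l^{e-\sigma}\ \text{ for } e\ge\sigma&\text{if } l=j,\ \sigma<b\le\sigma+k,\\
\zeta_l^{e-\sigma}\ \text{ for } \sigma\le e\le\sigma+k&\text{if } l=j,\ b>\sigma+k,\ \text{ or if } l<j,
\end{cases}$$
and $m_{il}(e)=0$ for the other values of $e$.

The $i$-th module and variety are those reached in (ii) after the directions $l<j$ have been completed and $a_j$ has been raised to $\min(k,\max(b-\sigma_j^i,0))$. The contraction in direction $j$ is included if $b>\sigma_j^i+k$. For $j=1$ we make two amendments. If $b\le\sigma_1^i$, the $i$-th variety is $\gamma_i\Sig_i$. Also, we add to the image of $V$ the elements $(F_i\,m_{i1}(e))_i$ with $(F_i)\in U$ and $b\le e<\max_i\sigma_1^i$.

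For large $b$, the state $(j,b)$ is the state $(j+1,0)$, or that of Step 2 if $j=n-1$. The space of the state $(1,0)$ is contained in (\ref{eW}). So it suffices to deduce regularity in the state $(j,b)$ from regularity in the state $(j,b+1)$. We connect the two states by two degenerations.

The first one acts as follows. If $\sigma_j^i=b$, let $\theta_{ij}\to0$ when $j>1$, and let $\gamma_i$ run through the family in (i) when $j=1$. If $\sigma_j^i+k=b$, apply the contraction to the $i$-th module.

The second one is the passage to $\gr$ with respect to the submodule whose $i$-th summand is
$$0\quad\text{if } b\ge\sigma_j^i+k,\qquad\zeta_j^{\,b-\sigma_j^i+1}R\quad\text{if }\sigma_j^i\le b<\sigma_j^i+k,\qquad(\zeta_j+\theta_{ij})R\quad\text{if } b<\sigma_j^i\ .$$
The terms with $\beta_j>b$ lie in this submodule, and we send the other terms to the quotient. In the third case we identify the submodule with the whole $i$-th module, dividing by $\zeta_j+\theta_{ij}$.

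Let $j>1$. In the third case $\theta_{ij}$ has already been given a general nonzero value, at $b=\sigma_j^i$. So we have divided by a unit, which preserves the variety, and we arrive at the state $(j,b+1)$.

Let $j=1$. Then we arrive at the state $(1,b+1)$ with an extra summand $\oR$ for each $i$ with $\sigma_1^i>b$. By Lemma \ref{lround}(2), the limit contains the product of the varieties of that state with $\nn^{2\kap}$ in each extra summand. The terms coming from $U$ with $e=b$ map onto the sum of the corresponding spaces $\oR/\nn^{2\kap+1}$. All other terms map to zero there, by the choice of $\pi_b$. So Lemma \ref{lext}(2) gives regularity in the limit.

In both cases we apply Lemma \ref{llift} twice. This fixes $\theta_{ij}$ or $\gamma_i$ for those $i$ with $\sigma_j^i=b$. All the $\theta_{ij}$ are fixed before $U$ enters.
\end{proof}

\subsection{Proof of Proposition \ref{pmain}}\label{sproof}
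It is enough to obtain the bound $(1+O(\eps))D$ for $\eps\le1$. Since $m\ge1$, a small $\delta$ forces $D$ to be large.

{\bf Step 1. Choice of parameters.} By Lemma \ref{lnat}(4), each $S_p$ contains a translate of the square of a general tangent space. Choose the coordinate $z$ generally for each $p$. By (\ref{elech}) and Lemmas \ref{lnorm}(1) and \ref{llift}, we may assume that the $S_p$ have types $(\kap,\ell_p)$, with
$$\sum\ell_p=O(D^n),\qquad\kap=O\bigl(D\,(m/D)^{1/(n-1)^2}\bigr)=O\bigl(\delta^{1/(n-1)^2}D/\log^nD\bigr)\ .$$
Apply Lemma \ref{lsplit} with $r=\lceil(C\log D)^n\rceil$ and with $K,K_p$ very large. Then apply Lemma \ref{lhor} to $\Sig_1,\dots,\Sig_r$, with $k=O(Dr^{-1/n}+\kap)$. Choosing first $C$ large and then $\delta$ small, we achieve
\begin{equation}\label{epar}
r\kap\le\eps D,\qquad k\le\frac{\eps^2D}{6n\log D}\ .
\end{equation}
Moreover,
$$\sum\codim\Sig_i\le\frac{D^n}{n!}+O(D^{n-1})\le\binom{d_0+n}n$$
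for an integer $d_0$ with $D\le d_0\le D+O(1)$. Put $d_1=d_0+(n+1)k$.

{\bf Step 2. Random shifts.} Let $\kp_d$ be the space of polynomials of degree $\le d$ in the $n$ functions
\begin{equation}\label{ecoord}
v_1,\quad v_1x,\quad v_1v_2,\quad\dots,\quad v_1v_{n-1}\ .
\end{equation}
It is spanned by the monomials $x^ev^\beta$ with $\beta_1\le d$ and $e\le\rho(\beta)$, where $\rho(\beta)=\beta_1-\beta_2-\dots-\beta_{n-1}$.

For each $i$, independently, choose a monomial $x^ev^\beta\in\kp_{d_0}$ uniformly at random, and put $\sigma^i=\beta+(nk,0,\dots,0)$. Every $\beta\in\sigma^i+\Lambda$ then has $\beta_1\le d_1$ and $\rho(\beta)\ge0$. Fix one of the at most $(d_1+1)^{n-1}$ indices $\beta$ with these two properties. For $\alpha\in\Lambda$ we have $\rho(\beta-\alpha)-nk+1\le\rho(\beta)$, so the probability that $\sigma^i=\beta-\alpha$ is at most $\rho(\beta)/\binom{d_0+n}n$.

Extend $\nu_i$ by zero outside $\Lambda$. The sum $\sum_i\nu_i(\beta-\sigma^i)$ has independent terms with values in $[0,k]$. Its mean is at most $\rho(\beta)\le d_1$, and its variance is at most $kd_1$. By Bernstein's inequality and (\ref{epar}), it exceeds $\rho(\beta)+\eps d_1$ with probability at most
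$$\exp\Bigl(-\frac{\eps^2d_1}{3k}\Bigr)\le D^{-2n}\ .$$
Hence the shifts can be chosen so that $\lambda(\beta)\le\rho(\beta)+\eps d_1+r$ for all these $\beta$. Fix such shifts, and the numbers $\theta_{ij}$ given by Lemma \ref{lhor}.

{\bf Step 3. A regular space in $A_0$.} Put
$$w=(1+y_1)^r-1,\qquad U_0=\C[w,y_2,\dots,y_{n-1}]_{\le2\kap'}\ .$$
In $R^r$ we have $w=x^r-1$. The elements $1,x,\dots,x^{r-1}$ form a basis of $\oR^{\,r}$ over $\oR$. So they generate $R^r$ over $A_0$, and $\C[x]_{<r}U_0$ maps onto $(\oR/\nn^{2\kap'+1})^r$.

For $j\ge2$ choose polynomials $a_j,b_j$ of degree $<r$ such that $a_j+(x^r-1)b_j$ has value $\theta_{ij}$ and derivative $0$ at each $\omega_i$. We replace the definition of $v_j$ in (\ref{exv}) by
\begin{equation}\label{evj}
v_j=y_j+a_j(x)+w\,b_j(x)\ .
\end{equation}
On each copy of $R$ this amounts to an automorphism $y_j\mapsto y_j+O(y_1^2)$, $j\ge2$. It belongs to $B$, so it preserves $\Sig_i$ and normalizes $G$. Therefore the conclusion of Lemma \ref{lhor} is unaffected.

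Let $h$ be the least multiple of $r$ exceeding $\eps d_1+r(2\kap'+3)$. By Step 2 and Lemmas \ref{lhor} and \ref{lext}(1), the space $\C[x]_{<h}U_0\kp_{d_1}$ is regular over $A_0$ for some product $\prod\gamma_i\Sig_i$. Also $U_0$ is regular for $\nn^{2\kap}\subset\oR$. The tuple $\gamma=(\gamma_i)$ is an automorphism of $A_0$, and $\gr(\gamma\Sig)\supset\nn^{2\kap}\times\prod\gamma_i\Sig_i$ by Lemma \ref{lsplit}. Put
$$V_0=U_0\oplus v_1\,\C[x]_{<h}\,U_0\,\kp_{d_1}\subset A_0\ .$$
Since $v_1/z$ is a unit of $R^r$, the space $\gr V_0$ is regular for $\gr(\gamma\Sig)$. By Lemma \ref{llift}, $\gamma^{-1}V_0$ is regular for $\Sig$.

{\bf Step 4. Return to polynomials.} For $t\ne0$ define functions near the points $(p+1,0)$ of section \ref{ssplit} by
$$x=z(1+y_1),\qquad v_1=\frac t{x^r-1-w}=\frac t{(1+y_1)^r(z^r-1)}\ ,$$
and by (\ref{evj}). At these points $x,w,v_2,\dots,v_{n-1}$ are local coordinates, and $w$ can be replaced by the unit $v_1$. So the functions (\ref{ecoord}) identify neighbourhoods of these points with neighbourhoods of $s$ points of $\C^n$. These points are distinct, since the values of $x$ are. Thus $\kp_d$ now is the space of polynomials of degree $\le d$ on $\C^n$. Put
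$$V_t=U_0+v_1HU_0\kp_{d_1},\qquad H=\mathrm{span}\{x^ew^a\ :\ e<r,\ a<h/r\}\ .$$
For $e<r$, partial fractions give
$$v_1x^e=\sum_i\frac{\omega_i^{e+1}}r\,(1+y_1)^{e-r}\,tu_i\ .$$
So $V_t$ is spanned by polynomials in $y$, $(1+y_1)^{-1}$ and the $tu_i$. Under (\ref{edeg}) these generators tend to generators of $V_0$.

Write $\gamma_i^{-1}$ as $y\mapsto y+z\phi_i(z,y)$. Only finite jets matter, so we may take the $\phi_i$ to be polynomials. In all the functions above replace $y$ by $y+\sum_itu_i\,\phi_i(tu_i,y)$. For small $t$ this substitution is close to the identity near the points $(p+1,0)$, so the description of $\kp_d$ remains valid. The generators of $V_t$ now tend to generators of $\gamma^{-1}V_0$. By Step 3 and Lemma \ref{llift}, $V_t$ is regular for $\prod S_p$ for general $t$.

Finally,
$$v_1x\in\kp_1,\qquad v_1^rw=(v_1x)^r-v_1^r-tv_1^{r-1}\in\kp_r\ ,$$
and by (\ref{evj}) the other generators of $U_0$ lie in $v_1^{-2r}\kp_{2r}$. Hence $v_1^eV_t\subset\kp_{d_1+1+e}$ with $e=h+4r\kap'$. Multiplication by the unit $v_1^e$ preserves the cones $S_p$. Thus, by (\ref{epar}),
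$$\ord(S_1,\dots,S_s)\le d_1+1+h+4r\kap'=(1+O(\eps))D\ .\eqno\Box$$

\section{Analytic order of a singular point. Hypersurfaces with prescribed singularities}\label{s3}

\begin{theorem}\label{t1}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Let $d\ge2$, and let $f_1,\dots,f_s$ define isolated hypersurface singularities in $(\C^n,0)$ such that
$$\max_i\,\mt f_i\le\frac{\delta d}{\log^qd},\qquad\sum_{i=1}^s\bigl(\tau(f_i)+n^2+n+1\bigr)\le(1-\eps)\frac{d^n}{n!}\ .$$
Then there is an irreducible hypersurface of degree $d$ in $\PP^n$ which satisfies (\ref{eT}) and has exactly $s$ singular points, of the analytic types $\{f_i=0\}$.
\end{theorem}

\begin{theorem}\label{t2}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ such that every isolated singularity with $\tau\ge2$ and $\mt f\le\delta\,\tau^{1/n}/\log^q\tau$ satisfies
$$(n!\,\tau)^{1/n}-\frac{n-1}2\ \le\ e^a(f)\ \le\ (1+\eps)(n!\,\tau)^{1/n}\ .$$
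\end{theorem}

\begin{lemma}\label{lglob}
The conclusion of Theorem \ref{t1} holds whenever $d\ge\ord(\Sig^K(f_1),\dots,\Sig^K(f_s))+3$.
\end{lemma}

\begin{proof}
Take points $p_i$ and local coordinates as in the definition of the order. The product of the orbits is smooth and natural. So, by regularity, the space of polynomials of degree $\le d-3$ meets it transversally at some point. Let $X$ be a neighbourhood of this point in the set of polynomials of degree $\le d$ lying in the product. For $F\in X$, let $Z_F$ be the scheme defined by the tangent ideals of the orbits at $F$. It contains the Tjurina schemes of $F$ at the points $p_i$. If $X$ is small enough, then it is smooth, and
$$H^1(\kj_{Z_F}(d-3))=0,\qquad T_FX=H^0(\kj_{Z_F}(d))\ .$$
By Castelnuovo--Mumford regularity, $T_FX$ has no base points in $\PP^n$ other than the $p_i$. Hence $\{(F,p):F(p)=0,\ p\ne p_1,\dots,p_s\}$ is smooth. By Sard's theorem, a general $F\in X$ defines a hypersurface of degree $d$ with no further singular points. It satisfies (\ref{eT}).

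For $n\ge3$ it is irreducible, since its singularities are isolated. For $n=2$, suppose that $F=F_1F_2$. The complete intersection $\{F_1=F_2=0\}$ is a subscheme of $Z_F$. By the Cayley--Bacharach theorem it imposes dependent conditions on curves of degree $d-3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
Choose $\eps'>0$ with $(1+\eps')(1-\eps)^{1/n}<1$. Apply Proposition \ref{pmain} to the orbits $\Sig^K(f_i)$, with $\eps'$, $D=(1-\eps)^{1/n}d$ and $m=\max\mt f_i+1$. Its hypotheses hold by (\ref{ecod}) if $\delta$ is small. Then $d$ is large, so the order is at most $d-3$, and Lemma \ref{lglob} gives Theorem \ref{t1}.

The case $s=1$ gives the upper bound in Theorem \ref{t2}. For the lower bound, (\ref{eT}) implies
$$\tau\le\binom{d-1+n}n\le\frac1{n!}\Bigl(d+\frac{n-1}2\Bigr)^n\ .\qedhere$$
\end{proof}

\section{Analytic order of a critical point: upper and lower bounds}\label{s4}

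\begin{theorem}\label{t3}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ such that every isolated critical point with $\mu\ge2$ and $\mt f\le\delta\,\mu^{1/n}/\log^q\mu$ satisfies
$$d(f)\le(1+\eps)(n!\,\mu)^{1/n}\ .$$
\end{theorem}

\begin{proof}
Apply Proposition \ref{pmain} to $\Sig^R(f)$, with $D^n=n!\,(\mu+n^2+n)$ and $\eps/2$ in place of $\eps$.
\end{proof}

The definition of $d(f)$ involves no transversality, so the optimality of the constant needs a separate argument.

\begin{theorem}\label{t4}
For any $a\ge m\ge2$ there is a germ $f$ with $\mt f=m$ and $\mu=(m-1)(a-1)^{n-1}$ such that
$$\binom{d(f)+n}n\ge\Bigl(1-\frac{n+1}{m-1}\Bigr)\mu\ .$$
\end{theorem}

Taking $m$ large and letting $a\to\infty$, we see that $n!$ cannot be replaced by a smaller number in Theorem \ref{t3}.

\begin{proof}
Give $x_1$ the weight $1/m$ and $x_2,\dots,x_n$ the weight $1/a$. Let $\omega\le n/m$ be the sum of the weights. Let $\mathcal B$ be the monomial basis of the Milnor algebra of $f_0=x_1^m+x_2^a+\dots+x_n^a$, and let $E\subset\mathcal B$ consist of the monomials of weight $>1$. Put
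$$f=f_0+\sum_{x^\alpha\in E}c_\alpha x^\alpha$$
with general coefficients. This germ is semiquasihomogeneous, so $\mathcal B$ is also a basis of $R/J(f)$.

Put $d=d(f)$ and take $K$ large. Consider the triples $(F,\varphi,c)$, where $F$ is a polynomial of degree $\le d$, $\varphi$ is a jet of an automorphism, and $F\circ\varphi\equiv f\bmod\mm^K$. They dominate the space of coefficients $c$. Differentiating the congruence at a general triple of a dominating component, we get
$$E\subset V+J(f),\qquad V=\{F'\circ\varphi:\deg F'\le d\}\ .$$

Let $\kj$ be the multiplier ideal on $\PP^n$ of $(1-\eta)\{F=0\}$, for a small $\eta>0$. The origin is an isolated point of its zero scheme, if it belongs to it. By Howald's formula for nondegenerate germs \cite{Ho}, the stalk $\kj_0$ is generated, in the coordinates $x$, by the monomials of weight $\ge1-\omega$. In particular, $\kj_0$ contains $E$ and $J(f)$. Nadel's vanishing theorem \cite{La} gives $H^1(\kj(d))=0$, so $V$ maps onto $R/\kj_0$. Therefore
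$$\dim V\ge\#E+\dim R/\kj_0\ge\mu-\#\{\text{monomials in $\mathcal B$ of weight in }[1-\omega,1]\}\ .$$
For fixed $\alpha_2,\dots,\alpha_n$, at most $n+1$ of the $m-1$ values of $\alpha_1$ give a weight in this interval.
\end{proof}

\section{Plane germs of arbitrary multiplicity}\label{s5}

\begin{theorem}\label{t5}
Every isolated critical point in two variables satisfies
$$d(f)<\sqrt{8(\mu+6)}-1,\qquad e^a(f)<\sqrt{8(\tau+7)}+2\ .$$
\end{theorem}

\begin{proof}
By (\ref{ecod}) and Lemma \ref{lglob}, it suffices to show that $\ord(\Sig)<\sqrt{8c}-1$ for a natural variety $\Sig\subset\C[[z,y]]$ of codimension $c\ge1$.

The ideals of colength $c$ form a variety of dimension $c-1$ \cite{Br}. So the ideal $T'$ of Lemma \ref{lnat}(4) has colength at most $2c-1$. It lies in $\lim t\Sig$. By Borel's theorem, a further limit under automorphisms with triangular linear part contains a monomial ideal $I$ of the same colength, stable under $y\,\partial/\partial z$ and $z^2\partial/\partial y$.

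Let $k$ be minimal with $z^k\in I$. The first derivation shows that $I\supset\mm^k$. The second shows that $z^iy^j\notin I$ for $i+2j<k$. Hence $(k+1)^2-1\le4(2c-1)$. The polynomials of degree $\le k$ are regular for $\mm^k$, as one sees by taking for $X$ the space of forms of degree $k$. Lemma \ref{llift} now gives $\ord(\Sig)\le k<\sqrt{8c}-1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} J. Alexander and A. Hirschowitz. An asymptotic vanishing theorem for generic unions of multiple points. {\it Invent. Math.} {\bf 140} (2000), 303--325.
\bibitem{Br} J. Brian\c con. Description de $\mathrm{Hilb}^n\C\{x,y\}$. {\it Invent. Math.} {\bf 41} (1977), 45--89.
\bibitem{BGM} J. Brian\c con, M. Granger and Ph. Maisonobe. Le nombre de modules du germe de courbe plane $x^a+y^b=0$. {\it Math. Ann.} {\bf 279} (1988), 535--551.
\bibitem{BPW} J. W. Bruce, A. A. du Plessis and C. T. C. Wall. Determinacy and unipotency. {\it Invent. Math.} {\bf 88} (1987), 521--554.
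\bibitem{GLS} G.-M. Greuel, C. Lossen and E. Shustin. {\it Singular algebraic curves}. Springer, 2018.
\bibitem{GS} G.-M. Greuel and E. Shustin. Plane algebraic curves with prescribed singularities. arXiv:2008.02640.
\bibitem{GH} P. Griffiths and J. Harris. Algebraic geometry and local differential geometry. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 12} (1979), 355--452.
\bibitem{HMS} J.-P. Henry, M. Merle and C. Sabbah. Sur la condition de Thom stricte pour un morphisme analytique complexe. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 17} (1984), 227--268.
\bibitem{Hi} H. Hironaka. Stratification and flatness. In: {\it Real and complex singularities (Oslo, 1976)}, Sijthoff and Noordhoff, 1977, 199--265.
\bibitem{H} A. Hirschowitz. La m\'ethode d'Horace pour l'interpolation \`a plusieurs variables. {\it Manuscripta Math.} {\bf 50} (1985), 337--388.
\bibitem{Ho} J. Howald. Multiplier ideals of sufficiently general polynomials. arXiv:math/0303203.
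\bibitem{La} R. Lazarsfeld. {\it Positivity in algebraic geometry II}. Springer, 2004.
\bibitem{Le} C. Lech. Note on multiplicities of ideals. {\it Ark. Mat.} {\bf 4} (1960), 63--86.
\bibitem{RS} D. Rees and R. Y. Sharp. On a theorem of B. Teissier on multiplicities of ideals in local rings. {\it J. London Math. Soc.} {\bf 18} (1978), 449--463.
\bibitem{Sh} E. Shustin. Analytic order of singular and critical points. {\it Trans. Amer. Math. Soc.} {\bf 356} (2004), 953--985.
\bibitem{SW} E. Shustin and E. Westenberger. Projective hypersurfaces with many singularities of prescribed types. {\it J. London Math. Soc.} {\bf 70} (2004), 609--624.
\bibitem{St} I. A. B. Strachan. Frobenius manifolds: natural submanifolds and induced bi-Hamiltonian structures. {\it Differential Geom. Appl.} {\bf 20} (2004), 67--99.
\bibitem{Te} B. Teissier. Sur une in\'egalit\'e \`a la Minkowski pour les multiplicit\'es. {\it Ann. of Math.} {\bf 106} (1977), 38--44.
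\end{thebibliography}
\end{document}
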